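\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}

\begin{document}

\title[Smoothing with an arbitrary curvature bound]{Smoothing polyhedral spaces with an arbitrary lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete polyhedral space with simplices of constant curvature $\kappa$ and Alexandrov curvature at least $\kappa$ is a pointed Gromov--Hausdorff limit of Riemannian orbifolds of the same dimension with cosectional curvature at least $\kappa$. The constant $\kappa$ is arbitrary, and the space may be noncompact or have boundary. This extends the theorem of Bamler and Cabezas-Rivas on compact Euclidean polyhedral spaces without boundary. The main step is local: the metric can be smoothed inside any neighborhood of its singular set with an arbitrarily small pointwise loss in the lower curvature bound. It rests on an exact curvature formula for a family of caps of varying size along a face.
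\end{abstract}

\maketitle

\section{Introduction and main results}

An Alexandrov space need not be a noncollapsed limit of Riemannian manifolds with a lower curvature bound: Kapovitch \cite{Ka} found obstructions in the topology of its spaces of directions. Petrunin \cite{Pe} studied $\kappa$-polyhedral spaces, which are glued from simplices of constant curvature $\kappa$, and conjectured that polyhedral spaces can be smoothed once orbifolds are admitted; see also \cite{LMPS}. Bamler and Cabezas-Rivas \cite{BCR} recently proved this for spaces that are compact, Euclidean and without boundary. We remove all three restrictions and keep the exact curvature bound.

\begin{thm}[\textbf{Smoothing for all curvature bounds}]\label{thm:main}
Let $\kappa\in\R$, and let $P$ be a $\kappa$-polyhedral space of dimension $n\geq2$ with Alexandrov curvature at least $\kappa$, possibly noncompact and possibly with boundary. Then $P$ is a pointed Gromov--Hausdorff limit of complete $n$-dimensional Riemannian orbifolds with $\Rm\succeq\kappa$. If $\kappa\neq0$ or if $P$ is compact, these orbifolds can be chosen homeomorphic to $P$.
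\end{thm}

Here $\Rm\succeq\kappa$ means that the cosectional curvature is at least $\kappa$. That is, the curvature tensor minus that of constant curvature $\kappa$ is geometrically nonnegative; see Section~\ref{sec:cone}. In particular the curvature operator and the sectional curvature are at least $\kappa$. Boundary points of $P$ become points of orbifold mirrors.

Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS} treated compact Euclidean spaces of dimension three. Both their proof and that of \cite{BCR} begin with smoothings whose negative curvature is not pointwise small, and remove it by Ricci flow. This does not give Theorem~\ref{thm:main} for $\kappa<0$, because the available flow estimates keep a negative lower bound only up to a constant factor \cite{BCW}. It also requires uniform geometric bounds, which a noncompact space need not have. We show instead that the negative curvature can be made pointwise small from the start. Let $d$ be the distance of $P$, let $S$ be its singular set, and let $g_P$ be the constant curvature metric on $P\setminus S$.

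\begin{thm}[\textbf{Local smoothing}]\label{thm:local}
Let $P$ be as in Theorem~\ref{thm:main}. Let $U$ be a neighborhood of $S$, let $Y\subset P$ be compact and let $\eps\in(0,1)$. Then the topological space $P$ carries a smooth orbifold structure and a complete Riemannian metric $g$ such that
\begin{enumerate}
\item[(a)] $\Rm_g\succeq\kappa-\eps$ at every point;
\item[(b)] $g=g_P$ outside $U$;
\item[(c)] $d_g\geq(1-\eps)d$ on $P\times P$, and $d_g\leq d+\eps$ on $Y\times Y$.
\end{enumerate}
\end{thm}

To our knowledge this is new even for compact Euclidean spaces. The loss of $\eps$ in (a) cannot be avoided if (b) is required; see Remark~\ref{rmk:sharp}.

The construction also shows that Kapovitch's obstruction is the only obstruction to smoothing by manifolds. For compact Euclidean spaces this was expected in \cite{LMPS} and can be read off from the construction in \cite{BCR}.

\begin{cor}\label{cor:manifold}
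Let $P$ be as in Theorem~\ref{thm:main} and without boundary. The following are equivalent.
\begin{enumerate}
\item[(i)] $P$ is a pointed limit of complete Riemannian $n$-manifolds with $\Rm\succeq\kappa$.
\item[(ii)] $P$ is a pointed limit of complete Riemannian $n$-manifolds with a uniform lower sectional curvature bound.
\item[(iii)] Every link of dimension at least two is simply connected.
\end{enumerate}
\end{cor}

We also obtain Ricci flows starting from all compact spaces in this class.

\begin{cor}\label{cor:flow}
Let $P$ be as in Theorem~\ref{thm:main} and compact. There is a Ricci flow $g(t)$, $t\in(0,t_0]$, on an orbifold homeomorphic to $P$, with $|\Rm|\leq C/t$, that converges to $P$ in the Gromov--Hausdorff sense as $t\searrow0$. It satisfies $\Rm\succeq\kappa$ if $\kappa\geq0$, and $\Rm\succeq-C$ if $\kappa<0$.
\end{cor}

For the uniqueness of such flows on manifolds, see Flower--Lee--Schulze \cite{FLS}.

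\medskip

We outline the proof of Theorem~\ref{thm:local}. As in \cite{BCR}, the singular faces are filled in order of decreasing dimension. Along a face $F$ the normal cone is replaced by a smooth cap $\gamma$, whose size $\varphi$ tends to zero at $\partial F$ and is homogeneous near each smaller face. The difficulty is that the variation of $\varphi$ creates curvature of order $\varphi^{-2}$, however small the cap is.

We compute this curvature exactly, by realizing the new metric on a submanifold of a warped product whose warping function is linear and has null gradient. Apart from a harmless term, the result involves only the curvature of $\gamma$ and the two forms
\[
H=-\nabla^2\varphi,\qquad E=\gamma-\nabla^2(r^2/2),
\]
where $r$ is the radial coordinate of the cap. The dangerous terms are $H\wedge E$ and $E\wedge E$. We choose $\varphi$ concave, and we construct caps for which $E$ is almost nonnegative and $\Rm_\gamma$ almost dominates $E\wedge E$. The first term then has the right sign and the second is absorbed. Since the errors are pointwise small, the links of the smaller faces have $\Rm\succeq1-\delta$, and the induction continues.

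Ricci flow enters only in smoothing cones over \emph{smooth} links and in removing the final $\eps$ when $\kappa=0$. In both places we use the existence theorem of \cite{BCR}, but we do not use their smoothing theorem. The slow interpolation of link metrics and the integral argument in Proposition~\ref{prop:isolated} also follow \cite{BCR}. For the curvature operator, cones over smooth links were smoothed earlier by Deruelle \cite{De} and Gianniotis--Schulze \cite{GS}. A concave scale function along edges appears in \cite{LMPS}. Our warped product is reminiscent of the ambient metric of Fefferman--Graham \cite{FG}. For noncompact Euclidean spaces we adapt the doubling argument of Cabezas-Rivas and Wilking \cite{CW}.

Two questions remain. When $\kappa=0$ and $P$ is noncompact, our orbifolds with $\Rm\succeq0$ are compact, and we do not prove that they can be chosen homeomorphic to $P$. We also do not treat simplices of variable curvature.

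\medskip

Section~\ref{sec:background} collects the background. Section~\ref{sec:caps} constructs the caps, and Section~\ref{sec:formula} proves the curvature formula. Theorem~\ref{thm:local} is proved in Section~\ref{sec:construction}, and the remaining results in Section~\ref{sec:exact}.

\section{Background material}\label{sec:background}

Orbifolds are smooth, effective and connected, and their local groups may contain reflections. A \emph{mirror point} is a point whose local group is generated by one reflection. A compact orbifold is called closed.

\subsection{Polyhedral spaces}
A \emph{$\kappa$-polyhedral space} is a complete length space with a locally finite triangulation by simplices of the model space of constant curvature $\kappa$. We rescale so that $\kappa\in\{-1,0,1\}$. Spherical simplices are taken to lie in open hemispheres. We write $L_F$ for the link of a face $F$, and $C(L)$ for the cone over $L$.

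Suppose that $P$ has dimension $n$ and curvature at least $\kappa$. Then the following hold; see \cite[Chapter~12]{AKP}. Every face lies in an $n$-simplex, and every $(n-1)$-face lies in one or two of them. The link of a face of codimension at least two is connected. In codimension two it is a circle of length at most $2\pi$ or an interval of length at most $\pi$.

A point is \emph{regular} if it has a neighborhood isometric to an open subset of the model space or of a closed half-space in it. The other points form a subcomplex $S$ of dimension at most $n-2$, whose faces we call \emph{singular}. We regard $(P\setminus S,g_P)$ as an orbifold of constant curvature $\kappa$ whose boundary points are mirror points. Its intrinsic distance is the restriction of $d$.

\subsection{Geometrically nonnegative curvature}\label{sec:cone}
For symmetric bilinear forms $A,B$ put
\[
(A\wedge B)_{ijkl}=\tfrac12\big(A_{ik}B_{jl}+A_{jl}B_{ik}-A_{il}B_{jk}-A_{jk}B_{il}\big).
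\]
Thus $g\wedge g$ is the tensor of constant curvature one. Let $\mathcal C$ be the cone of finite sums of tensors $A\wedge B$ with $A,B\geq0$. Diagonalizing $A$ and $B$ shows that $\mathcal C$ is generated by the squares of decomposable two-forms. It is therefore the cone of geometrically nonnegative curvature tensors. It is closed and contains $g\wedge g$ in its interior \cite[Section~3]{BCR}.

We write $R\succeq R'$ if $R-R'\in\mathcal C$, and we abbreviate $\Rm_g\succeq c\,g\wedge g$ to $\Rm_g\succeq c$. The following facts will be used without comment.
\begin{itemize}
\item The relation $\succeq$ does not depend on a metric, and it is preserved by pull-back under any linear map.
\item If $0\leq A\leq A'$ and $0\leq B\leq B'$, then $0\preceq A\wedge B\preceq A'\wedge B'$.
\item Every curvature tensor satisfies $R\succeq-C_n|R|_g\,g\wedge g$.
\end{itemize}
The warped product $ds^2+w(s)^2h$ has curvature tensor
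\begin{equation}\label{eq:warped}
w^2\big(\Rm_h-w'^2\,h\wedge h\big)-2ww''\,ds^2\wedge h.
\end{equation}

\subsection{Results on Ricci flow}
Put $\ell=\min\{c\geq0:\Rm\succeq-c\}$. An $n$-orbifold satisfies the \emph{$(\alpha,D,\Upsilon)$-segment inequality} \cite[Definition~1.4]{BCR} if the following holds whenever $0<r=d(x,y)\leq1$. There is a random constant-speed curve of length at most $Dr$ from $B(x,\alpha r)$ to $B(y,\alpha r)$, and the law of its point at a uniformly random parameter is at most $\Upsilon r^{-n}$ times the Riemannian measure.

We need this in two situations. In each it holds for every $\alpha\in(0,1]$, with $D$ independent of $\alpha$ and with a uniform $\Upsilon=\Upsilon(\alpha)$. The first is that of uniformly noncollapsed orbifolds with $\Ric\geq-(n-1)$. There one uses minimizing geodesics between random points and \cite[Theorem~2.11]{CC}. The second is that of metrics on $\Sph^n$ that are uniformly bi-Lipschitz to the round one. There one uses reparametrized round geodesics.

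\begin{thm}[{\cite[Theorems~1.5 and~5.9]{BCR}}]\label{thm:BCR}
Given $n\geq2$ and $v,D>0$, there are $\alpha,t_0,K>0$, and given also $\Upsilon$ there is $\eps_0>0$, with the following property. Suppose that a closed Riemannian $n$-orbifold satisfies the $(\alpha,D,\Upsilon)$-segment inequality. Suppose also that, for some $\eps\leq\eps_0$ and all balls of radius $r\leq1$,
\[
vr^n\leq\vol B(x,r)\leq v^{-1}r^n,\qquad\int_{B(x,r)}\ell^{5/4}\,d\mu\leq\eps r^{n-5/2}.
\]
Then its Ricci flow exists on $[0,t_0]$, and for $t\in(0,t_0]$:
\begin{enumerate}
\item[(i)] $|\Rm|\leq K/t$ and $\vol_tB_t(x,\sqrt t)\geq t^{n/2}/K$;
\item[(ii)] $\ell(\cdot,t)\leq K\sqrt\eps/t$ and $\ell(\cdot,t)\leq K\max\ell(\cdot,0)$;
\item[(iii)] $d_t(x,y)\leq2Dr$ whenever $d_0(x,y)\leq r\leq1$ and $t\leq r^2$.
\end{enumerate}
\end{thm}

This is the case $\beta=1/4$ of the cited theorems. The second bound in (ii) is their estimate (B6), which bounds $\ell(\cdot,t)$ by a Gaussian average of $\ell(\cdot,0)$.

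\begin{lemma}\label{lem:b}
On closed orbifolds, Ricci flow preserves $\Rm\succeq c$ for every $c\geq0$. Along a flow with $\Rm\succeq0$, the function $b=\max\{c:\Rm\succeq c\}$ satisfies $(\partial_t-\Delta)b\geq0$ in the barrier sense, and hence in the sense of distributions.
\end{lemma}

\begin{proof}
The cone $\mathcal C$ is invariant under Hamilton's ODE $R'=2Q(R)$ by \cite[Proposition~3.5]{BCR}. So $\Rm\succeq0$ is preserved.

At a given point, write $\Rm=\bar R+b\,g\wedge g$ with $\bar R\in\partial\mathcal C$. Let $\Lambda$ be a linear functional that is nonnegative on $\mathcal C$, with $\Lambda(\bar R)=0$ and $\Lambda(g\wedge g)=1$. Extend it by parallel transport in space and time. Then $\Lambda(\Rm)\geq b$ nearby, with equality at the point, and there $(\partial_t-\Delta)\Lambda(\Rm)=2\Lambda(Q(\Rm))$. Invariance gives $\Lambda(Q(\bar R))\geq0$. By \cite[Lemma~2.1]{BW}, the difference $Q(\Rm)-Q(\bar R)$ is a combination of $\Ric(\bar R)\wedge g$ and $g\wedge g$ with nonnegative coefficients, so it lies in $\mathcal C$. This proves the inequality, and the maximum principle gives the first assertion.
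\end{proof}

Finally, on a closed orbifold of dimension at least three with positive curvature operator, the normalized Ricci flow converges to a metric of constant curvature \cite[Theorem~1 and Proposition~5.2]{BW}. The same holds for metrics of positive curvature on $\Sph^2$ \cite{Ha}.

\section{Caps for cones over smooth links}\label{sec:caps}

\begin{defn}
A closed Riemannian orbifold $(L,h)$ of dimension $m\geq1$ is \emph{admissible} in each of the following cases:
\begin{itemize}
\item $m=1$, and $L$ is a circle of length at most $2\pi$ or an interval of length at most $\pi$;
\item $m=2$, and all orbifold points of $L$ are mirror points;
\item $m\geq3$.
\end{itemize}
\end{defn}

When $m=1$, curvature assumptions on $h$ are vacuous.

\subsection{Isolated cone points}

\begin{prop}\label{prop:isolated}
Let $(L,h)$ be admissible with $\Rm_h\succeq1$. Then $L$ is diffeomorphic to $\Sph^m/\Gamma$ for a finite group $\Gamma\subset O(m+1)$, which is trivial or generated by a reflection if $m=1$. Identify $C(L)$ with $\R^{m+1}/\Gamma$, with radial coordinate $r$. There is $C=C(L,h)$ such that for every $\tau\in(0,1)$ the set $\{r<\pi/2\}$ carries a smooth orbifold metric with these properties:
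\begin{itemize}
\item it satisfies $\Rm\succeq\frac12$;
\item it equals $dr^2+\sin^2r\,h$ for $r\geq\tau$;
\item every point of $\{r\leq\tau\}$ lies within distance $C\tau$ of $\{r=\tau\}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $m=1$. After doubling an interval, $h=a^2d\theta^2$ with $\theta\in\R/2\pi\mathbb Z$, and we may assume $a<1$. Put $r_0=\tau/2$. Replace $\{r\leq r_0\}$ by the spherical cap $ds^2+k^{-2}\sin^2(ks)\,d\theta^2$, $s\leq s_0$, where
\[
\cos(ks_0)=a\cos r_0,\qquad k^{-1}\sin(ks_0)=a\sin r_0,\qquad ks_0\leq\pi/2 .
\]
Then $k\geq1$ and $s_0\leq\tau$. The resulting warping function $w$ is $C^{1,1}$ and satisfies $w''\leq-w$. Mollify it near the junction, and reparametrize the radial variable by a map that is linear near the origin.

Now let $m\geq2$. By the convergence theorems recalled above, $L=\Sph^m/\Gamma$, and we lift $h$ to $\Sph^m$. By Lemma~\ref{lem:b}, its normalized flow stays in the interior of $\mathcal C$, and so does the round limit. Rescaling along this path gives a smooth path $h_\zeta$, $\zeta\in[0,1]$, of $\Gamma$-invariant metrics with $\Rm\succeq1$, such that $h_0$ is the standard round metric and $h_1=h$.

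Fix a smooth $\chi\colon\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Define smooth $\Gamma$-invariant metrics on $\Sph^{m+1}$ by
\[
g_j=dr^2+\sin^2r\,h_{\zeta_j(r)},\qquad\zeta_j(r)=\chi\big(1+j^{-1}\log(j\sin r)\big).
\]
They are uniformly bi-Lipschitz to the round metric. Where $\sin r\geq1/j$ they equal $g_\infty=dr^2+\sin^2r\,h$. For constant $\zeta$, formula \eqref{eq:warped} gives $\Rm\succeq1$. The variation of $\zeta_j$ changes the curvature by at most
\[
C\big(|\zeta_j'|/\sin r+|\zeta_j'|^2+|\zeta_j''|\big)\leq C/(j\sin^2r).
\]
Since $m+1>5/2$, Theorem~\ref{thm:BCR} applies to $g_j$ for large $j$, with $\eps=Cj^{-5/4}$. The flows $g_j(t)$ are $\Gamma$-invariant. By (i)--(iii) and Hamilton's compactness theorem, a subsequence converges up to diffeomorphisms to a flow $g(t)$, $t\in(0,t_0]$, on a closed manifold, with $\Rm\succeq0$.

Let $Z$ be a compact set that avoids the two poles. By Chen's local estimate \cite[Corollary~3.2]{Ch}, a bound $|\Rm|\leq K/t$ and a local initial curvature bound imply a local curvature bound for a uniform time. With Shi's estimates this gives
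\begin{equation}\label{eq:local}
\|g_j(t)-g_\infty\|_{C^2(Z)}\leq C_Z\,t
\end{equation}
for all large $j$ and all $t\leq t_Z$.

We claim that $\Rm_{g(t)}\succeq1$. Let $e=(1-b)_+\in[0,1]$, with $b$ as in Lemma~\ref{lem:b}. Since $e$ is a subsolution of the heat equation and the scalar curvature is nonnegative, $\int e\,d\mu_t$ is nonincreasing. Fix a small $\sigma>0$ and let $t\leq\sigma^2$. By (iii), the initial $\sigma$-balls about the poles lie in $g_j(t)$-balls of radius $2D\sigma$. By (ii) and volume comparison, these have volume at most $C\sigma^{m+1}$ for large $j$. On the complement we use \eqref{eq:local} and $\Rm_{g_\infty}\succeq1$. Letting $j\to\infty$, we find
\[
\int e\,d\mu_t\leq C_\sigma t+C\sigma^{m+1}
\]
for small $t$. Thus the integral tends to zero as $t\searrow0$, so $e\equiv0$. This proves the claim.

Given $\tau$, choose first a small $t\leq\tau^2$ and then a large $j$ in the subsequence. Then $\Rm_{g_j(t)}\succeq\frac34$, and $g_j(t)$ is as $C^2$-close to $g_\infty$ on $\{\tau/2\leq r\leq\tau\}$ as we wish. Interpolate between the two metrics on this annulus with a fixed radial cutoff, and divide by $\Gamma$. The distance bound follows from (iii).
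\end{proof}

\subsection{Caps with a Hessian bound}
In the next statement it is essential that $\delta$ does not depend on the link.

\begin{prop}\label{prop:cap}
For $m\geq1$ and $\eps\in(0,\frac12]$ there is $\delta=\delta(m,\eps)>0$ with the following property. Let $(L,h)$ be admissible of dimension $m$ with $\Rm_h\succeq1-\delta$. Put $\gamma_0=dr^2+r^2h$ and $\rho=r^2/2$. Then $C(L)$, identified with $\R^{m+1}/\Gamma$ as in Proposition~\ref{prop:isolated}, carries a smooth orbifold metric $\gamma$ such that, with $E=\gamma-\nabla^2_\gamma\rho$:
\begin{enumerate}
\item[(a)] $\gamma=\gamma_0$ on $\{r\geq\eps\}$, and $\gamma\geq(1-\eps)\gamma_0$ on $\{r>0\}$;
\item[(b)] $E\geq-\eps\gamma$;
\item[(c)] $\Rm_\gamma\succeq\theta\,E\wedge E-\eps\,\gamma\wedge\gamma$ for every $\theta\in[-2,2]$;
\item[(d)] every point of $\{r\leq\eps\}$ lies within $\gamma$-distance $2\eps$ of $\{r=\eps\}$.
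\end{enumerate}
\end{prop}

\begin{proof}
We construct $\gamma$ and $\rho$ in an auxiliary radial coordinate $s$, and set $r=\sqrt{2\rho}$ at the end. We use four small constants. First, $\delta$ and $\sigma<\eps/4$ depend only on $m$ and $\eps$. Next, $\tau\leq\sigma^2/2$ depends also on $(L,h)$. Finally, $\eta>0$ depends on all preceding choices. Below, $C$ depends only on $m$ and $\eps$.

\emph{The metric.} Put $\lambda=\sqrt{1-\delta}$. Then $\lambda^2h$ is admissible and has $\Rm\succeq1$. Choose a smooth nondecreasing function $\xi\leq2\sigma$ with $\xi(s)=s$ for $s\leq\sigma$. Define $w$ on $[0,\eps/2]$ by $w(0)=0$ and $w'=\lambda\cos(4\xi)$. Then $w$ is concave, and
\[
w=\tfrac\lambda4\sin4s\ \text{ on }[0,\sigma],\qquad\lambda(1-C\sigma^2)\leq w'\leq\lambda,\qquad1-C\sigma^2\leq sw'/w\leq1 .
\]
Taking $\xi$ constant for $s\geq2\sigma$, we can extend $w$ so that $w=s$ for $s\geq\eps$ and $\|w-s\|_{C^2[\eps/2,\eps]}\leq C(\delta+\sigma)$.

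On $\{s\leq\sigma\}$, the metric $ds^2+w^2h$ is $1/16$ times the singular metric of Proposition~\ref{prop:isolated} for the link $\lambda^2h$. We may therefore alter it on $\{s\leq\tau\}$ to obtain a smooth orbifold metric $\gamma$. Together with \eqref{eq:warped}, this gives
\begin{equation}\label{eq:capcurv}
\Rm_\gamma\succeq
\begin{cases}
8&\text{if }s\leq\sigma,\\
0&\text{if }\sigma\leq s\leq\eps/2,\\
-C(\delta+\sigma)&\text{if }s\geq\eps/2.
\end{cases}
\end{equation}
Only the lower bound $\Rm_h\succeq\lambda^2$ is used here, so $C$ is independent of $h$. For small $\tau$, every point of $\{s\leq\eps\}$ is within distance $2\eps$ of $\{s=\eps\}$.

\emph{The function.} Define $\rho(s)$ on $[0,\eps/2]$ with $\rho(0)=\rho'(0)=0$ and
\[
\eta\leq\rho''\leq1,\qquad\rho''=\eta\ \text{ on }[0,\tau],\qquad\rho''=1\ \text{ on }[2\tau,\eps/2].
\]
Then $s-2\tau\leq\rho'\leq s$ and $\rho'^2\leq2\rho\leq s^2$. Extend $\rho$ so that $\rho=s^2/2$ for $s\geq\eps$ and $\|\rho-s^2/2\|_{C^2[\eps/2,\eps]}\leq C\sigma$. The map $s\mapsto r=\sqrt{2\rho}$ is a diffeomorphism of $[0,\infty)$, linear near $0$ and equal to the identity for $s\geq\eps$. It thus induces a diffeomorphism of $\R^{m+1}/\Gamma$, and (d) holds.

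\emph{The estimates.} On $\{s\leq\tau\}$ we have $E=\gamma-\eta\nabla^2(s^2/2)$ and $\gamma_0=\eta(ds^2+s^2h)$. The metric $\gamma$ was fixed before $\eta$, and $ds^2+s^2h$ is bi-Lipschitz to it. So $0\leq E\leq2\gamma$ and $\gamma_0\leq\gamma$ on this set if $\eta$ is small. For $s\geq\tau$,
\[
E=(1-\rho'')\,ds^2+\Big(1-\frac{\rho'w'}{w}\Big)w^2h,\qquad\gamma_0=\frac{\rho'^2}{2\rho}\,ds^2+2\rho\,h .
\]
Hence $\gamma_0\leq(1+C(\delta+\sigma))\gamma$, which gives (a). On $[\tau,\eps/2]$ we have $0\leq E\leq\gamma$. For $s\geq\sigma$ we have $|E|_\gamma\leq C(\delta+\sigma)$, because $2\tau/s\leq\sigma$ there. This gives (b).

On $\{s\leq\sigma\}$, the bounds $0\leq E\leq2\gamma$ imply $\theta E\wedge E\preceq8\,\gamma\wedge\gamma$, so (c) follows from \eqref{eq:capcurv}. On $\{s\geq\sigma\}$, it follows from \eqref{eq:capcurv} and the smallness of $E$.
\end{proof}

\section{A curvature formula}\label{sec:formula}

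Let $(V,\langle\cdot,\cdot\rangle)$ be a Euclidean space if $\kappa\geq0$, and a Minkowski space if $\kappa=-1$. Let $\varphi$ be a smooth positive function on an open set $\Omega\subset V$. If $\kappa\neq0$, assume that $\Omega$ is a cone and that $\varphi$ is homogeneous of degree one. Let $\rho$ be a smooth function on a Riemannian orbifold $(N,\gamma)$. Define
\[
\Sigma=\begin{cases}\Omega\times N&\text{if }\kappa=0,\\
\{(y,z)\in\Omega\times N:\langle y,y\rangle+2\varphi(y)^2\rho(z)=\kappa\}&\text{if }\kappa\neq0,\end{cases}
\]
and let $g$ be the restriction to $\Sigma$ of
\begin{equation}\label{eq:metric}
\langle dy,dy\rangle+2\,d\varphi\,d(\varphi\rho)+\varphi^2\gamma .
\end{equation}
Products of one-forms are symmetric products. Put
\[
H=-\nabla^2\varphi,\qquad E=\gamma-\nabla^2_\gamma\rho,\qquad p=\langle\nabla\varphi,\nabla\varphi\rangle,\qquad q=|\nabla\rho|_\gamma^2-2\rho .
\]

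\begin{lemma}\label{lem:formula}
Where $pq<1$, the form $g$ is nondegenerate and
\begin{equation}\label{eq:formula}
\Rm_g-\kappa\,g\wedge g=\varphi^2\Rm_\gamma+\frac{2\varphi\,H\wedge E-q\,H\wedge H-p\,\varphi^2E\wedge E}{1-pq},
\end{equation}
where the tensors on the right are pulled back to $\Sigma$.
\end{lemma}

\begin{proof}
On $W=\Omega\times\{(u,v)\in\R^2:u>0\}\times N$ consider the semi-Riemannian metric
\[
g_W=\langle dy,dy\rangle+2\,du\,dv+u^2\gamma .
\]
This is a warped product over a flat base. Its warping function $u$ is linear and has null gradient, so $\Rm_W=u^2\Rm_\gamma$. A function $f$ on the base has Hessian $\nabla^2_{\rm base}f+u\langle\nabla u,\nabla f\rangle\gamma$, and $\nabla^2_W\rho=\nabla^2_\gamma\rho-2u^{-1}du\,d\rho$. Therefore
\[
\nabla_W^2u=0,\qquad\nabla_W^2v=u\gamma,\qquad\nabla_W^2(u\rho)=u\nabla^2_\gamma\rho,\qquad\nabla^2_W\varphi=-H .
\]

The map $(y,z)\mapsto(y,\varphi,\varphi\rho,z)$ pulls $g_W$ back to \eqref{eq:metric}. Its image is the common zero set of $f_1=u-\varphi$ and $f_2=v-u\rho$. We have $\nabla^2f_1=H$ and $\nabla^2f_2=uE$. The Gram matrix $G_{ab}=\langle\nabla f_a,\nabla f_b\rangle$ and its inverse are
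\[
(G_{ab})=\begin{pmatrix}p&1\\1&q\end{pmatrix},\qquad(G^{ab})=\frac1{1-pq}\begin{pmatrix}-q&1\\1&-p\end{pmatrix}.
\]
A joint level set with invertible Gram matrix is nondegenerate. By the Gauss equation, its curvature tensor is the restriction of
\[
\Rm_W+\sum_{a,b}G^{ab}\,\nabla^2f_a\wedge\nabla^2f_b .
\]
This proves \eqref{eq:formula} for $\kappa=0$.

For $\kappa\neq0$ there is a third equation $f_0=\kappa/2$, where $f_0=\frac12\langle y,y\rangle+uv$. We have $\nabla^2f_0=g_W$, and $\nabla f_0$ is the Euler field in the variables $(y,u,v)$. Since $f_1$ and $f_2$ are homogeneous in these variables and vanish on $\Sigma$, their gradients are orthogonal to $\nabla f_0$ there. Moreover, $\langle\nabla f_0,\nabla f_0\rangle=\kappa$ on $\Sigma$. So the third equation contributes exactly $\kappa^{-1}g\wedge g=\kappa\,g\wedge g$.
\end{proof}

To relate this to cones, let $N=C(L)$, $\gamma=\gamma_0=dr^2+r^2h$ and $\rho=r^2/2$. Substitute $x=\varphi(y)z\in C(L)$ and write $R=\varphi r$ for the radial coordinate of $x$. Expanding $d(\varphi r)^2$ shows that \eqref{eq:metric} becomes
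\begin{equation}\label{eq:product}
\langle dy,dy\rangle+dR^2+R^2h,
\end{equation}
and that the equation of $\Sigma$ becomes $\langle y,y\rangle+R^2=\kappa$. In this case $E=0$ and $q=0$, so \eqref{eq:formula} reads
\begin{equation}\label{eq:conecurv}
\Rm_g-\kappa\,g\wedge g=R^2(\Rm_h-h\wedge h).
\end{equation}

\section{Construction of the approximators}\label{sec:construction}

In this section we prove Theorem~\ref{thm:local}.

\subsection{Scale functions and tubes}
Let $F$ be a face. If $\kappa\neq0$, realize $F$ in the quadric $\langle y,y\rangle=\kappa$ of a Euclidean or Minkowski space $V_F$ of dimension $\dim F+1$, and let $\widehat F$ be the open cone over $\Int F$. If $\kappa=0$, let $V_F$ be the affine span of $F$ and put $\widehat F=\Int F$. In both cases $\widehat F=\{\lambda_i>0\text{ for all }i\}$, where the $\lambda_i$ are the linear (respectively affine) barycentric coordinates, indexed by the vertices of $F$. We also fix a Euclidean norm $|\cdot|$ on $V_F$.

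Fix a smooth probability density $\chi$ supported in $[\frac12,2]$. For a singular face $F$ and a small constant $c_F>0$, define on $\widehat F$
\[
\varphi_F(y)=c_F\int\min_i\big(\omega_i\lambda_i(y)\big)\prod_i\chi(\omega_i)\,d\omega .
\]
This function is concave, and it is homogeneous of degree one in the $\lambda_i$. The substitution $t_i=\omega_i\lambda_i$ shows that it is smooth, and that its derivatives with respect to the operators $\lambda_i\,\partial/\partial\lambda_i$ are bounded by $Cc_F\min_i\lambda_i$. Hence
\begin{equation}\label{eq:phi}
\tfrac12c_F\min_i\lambda_i\leq\varphi_F\leq2c_F\min_i\lambda_i,\qquad|d\varphi_F|\leq Cc_F,\qquad0\leq-\varphi_F\nabla^2\varphi_F\leq C|dy|^2 .
\end{equation}

Let $\Delta\supset F$ be a simplex. Each point of $\Delta$ splits orthogonally in $V_\Delta$ as $y+x$, with $y\in V_F$ and $x\perp V_F$. The orthogonal complement of $V_F$ is Euclidean. As $\Delta$ varies, the normal components $x$ define points of $C(L_F)$. Let $T_F$ be the set of points in the star of $F$ with
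\[
y\in\widehat F,\qquad|x|<\varphi_F(y).
\]
We write $y_F,x_F$ when the face must be specified. We also put $R_F=|x_F|$ and $z_F=x_F/\varphi_F(y_F)$.

\begin{lemma}\label{lem:tubes}
If the constants $c_F$ are small enough, the following hold for singular faces $F$ and $G$.
\begin{enumerate}
\item[(i)] $T_F$ is an open neighborhood of $\Int F$, contained in $U$ and in the open star of $F$. The coordinates $(y,z)$ identify it with the space $\Sigma$ of Section~\ref{sec:formula}, for $\Omega=\widehat F$, $N=\{r<1\}\subset C(L_F)$ and $\rho=r^2/2$. Moreover, $|\langle\nabla\varphi_F,\nabla\varphi_F\rangle|\leq1$, and $\varphi_F\leq\frac12$ on $\Int F$.
\item[(ii)] $T_F\cap T_G=\emptyset$ unless one of the two faces contains the other.
\item[(iii)] Let $G\subsetneq F$, and put $\vartheta=x_G/R_G\in L_G$ on $T_G\setminus G$. Whether a point of $T_G\setminus G$ lies in $T_F$ depends only on $\vartheta$. On $T_F\cap T_G$, both $\varphi_F(y_F)/R_G$ and $z_F$ depend only on $\vartheta$.
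\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $y\in\widehat F$ and $|x|<\varphi_F(y)$. By \eqref{eq:phi}, the barycentric coordinates of $y+x$ in $\Delta$ differ from those of $y$ by at most $Cc_F\min_{i\in F}\lambda_i(y)$. So for small $c_F$, the coordinates of the vertices of $F$ are positive and strictly exceed all the others. This gives (i) and (ii).

For (iii), let $x'$ be the orthogonal projection of $x_G$ to $V_F$. Then $y_F=y_G+x'$ and $x_F=x_G-x'$. For vertices $j\in F\setminus G$ we have $\lambda_j(y_F)=\lambda_j(x')$, where for $\kappa=0$ the right side denotes the linear part of $\lambda_j$. Since $|x'|\leq|x_G|<\varphi_G(y_G)$, a small $c_G$ ensures that
\[
\lambda_i(y_F)>4|\lambda_j(x')|\qquad\text{for all }i\in G,\ j\in F\setminus G .
\]
Hence $y_F\in\widehat F$ exactly when all these $\lambda_j(x')$ are positive. In that case the indices $i\in G$ never attain the minimum defining $\varphi_F(y_F)$. So $\varphi_F(y_F)$ is a function of $x'$ alone, homogeneous of degree one. This proves (iii).

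Each $c_F$ is subject to finitely many conditions, and these do not involve the other constants.
\end{proof}

We fix the constants $c_F$ from now on. If $\bar y\in\Int F$ denotes the point on the ray through $y$ (with $\bar y=y$ for $\kappa=0$), then on $T_F$
\begin{equation}\label{eq:ybar}
y=\big(1+2\kappa\,\varphi_F(\bar y)^2\rho(z)\big)^{-1/2}\,\bar y .
\end{equation}
Thus $(\bar y,z)$ identifies $T_F$ with $\Int F\times\{r<1\}$.

\subsection{Filling the faces}
The construction depends on a parameter $\eps_F\in(0,\frac12]$ for each singular face $F$. Let $M_k$ be the complement in $P$ of the singular faces of dimension less than $k$. We construct a smooth orbifold structure and a metric $g_k$ on $M_k$, for $k=n-1,\ldots,0$, with the following property.
\begin{itemize}
\item[$(*)$] Let $G$ be a singular face with $\dim G<k$. Then $T_G\cap M_k$ is the set where $R_G>0$ and $\vartheta$ lies in a certain open subset of $L_G$. This subset carries an orbifold structure and a metric $h$. The smooth structure on $T_G\cap M_k$ is the product structure, and $g_k$ is the restriction of \eqref{eq:product}.
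\end{itemize}
The metric $g_{n-1}=g_P$ on $M_{n-1}=P\setminus S$ satisfies $(*)$.

Suppose that $g_{k+1}$ has been constructed, and let $F$ be a singular $k$-face. Since $T_F\setminus\Int F\subset M_{k+1}$, the metric $h$ in $(*)$ is defined on all of $L_F$. Put $m=n-k-1$. The orbifold $(L_F,h)$ is admissible. For $m=1$ this is the angle condition. For $m=2$ it holds because the groups introduced in codimension two are trivial or generated by a reflection. We assume for now that
\begin{equation}\label{eq:linkcond}
\Rm_h\succeq1-\delta(m,\eps_F).
\end{equation}

Let $\gamma$ be the cap of Proposition~\ref{prop:cap} for $\eps=\eps_F$, and write $\varphi=\varphi_F$. Give $T_F=\Int F\times\{r<1\}$ the product orbifold structure. Define $g_k$ on $T_F$ as the restriction of \eqref{eq:metric}. By \eqref{eq:product}, the same formula with $\gamma_0$ in place of $\gamma$ gives $g_{k+1}$. Hence
\begin{equation}\label{eq:difference}
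g_k=g_{k+1}+\varphi^2z_F^*(\gamma-\gamma_0)\qquad\text{on }T_F\setminus\Int F .
\end{equation}
The change is supported in $A_F=\{|z_F|\leq\eps_F\}$, which is closed in $P\setminus\partial F$. We do this in the disjoint tubes of all singular $k$-faces, and keep $g_{k+1}$ elsewhere.

\begin{lemma}\label{lem:step}
There is a constant $C_F$, independent of the parameters and of $h$, with the following property. If $C_F\eps_F\leq\frac12$, then $g_k$ is a Riemannian metric on $T_F$, and
\begin{align}
g_k&\geq(1-C_F\eps_F)\,g_{k+1}&&\text{on }T_F\setminus\Int F,\label{eq:lower}\\
\Rm_{g_k}&\succeq\kappa-C_F\,\eps_F\,\varphi_F^{-2}&&\text{on }T_F.\label{eq:stepcurv}
\end{align}
If this holds for all singular $k$-faces, then $g_k$ satisfies $(*)$.
\end{lemma}

\begin{proof}
Write $\eps=\eps_F$. Let $C$ denote constants that depend only on $n$, $F$ and $\varphi_F$. If $g_F$ is the constant curvature metric of $F$, then on $T_F\setminus\Int F$
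\[
g_{k+1}=(1-\kappa R^2)\,g_F+\frac{dR^2}{1-\kappa R^2}+R^2h,\qquad R<\tfrac35 .
\]
Since $\varphi\,dr=dR-r\,d\varphi$, it follows from \eqref{eq:phi} that $|dy|^2+\varphi^2\gamma_0\leq Cg_{k+1}$. Now \eqref{eq:difference} and Proposition~\ref{prop:cap}(a) give \eqref{eq:lower}. In particular $g_{k+1}\leq2g_k$. Using \eqref{eq:difference} once more, we obtain
\begin{equation}\label{eq:compare}
|dy|^2+\varphi^2\gamma\leq Cg_k .
\end{equation}
By continuity this also holds along $\Int F$, so $g_k$ is positive definite.

We apply Lemma~\ref{lem:formula}. We have $|p|\leq1$. For $r\geq\eps$ we have $q=0$. For $r\leq\eps$, Proposition~\ref{prop:cap}(a) gives $|\nabla\rho|^2_\gamma\leq4\rho$, so $|q|\leq2\rho\leq\eps^2$. Thus $0<(1-pq)^{-1}\leq2$. By Proposition~\ref{prop:cap}(b),(c) and $H\geq0$,
\begin{align*}
\varphi^2\Big(\Rm_\gamma-\frac p{1-pq}E\wedge E\Big)&\succeq-\eps\,\varphi^{-2}\,(\varphi^2\gamma)\wedge(\varphi^2\gamma),\\
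\varphi\,H\wedge E&\succeq-\eps\,\varphi^{-2}\,(\varphi H)\wedge(\varphi^2\gamma),\\
-q\,H\wedge H&\succeq-\eps^2\varphi^{-2}\,(\varphi H)\wedge(\varphi H).
\end{align*}
By \eqref{eq:phi} and \eqref{eq:compare}, the forms $\varphi H$ and $\varphi^2\gamma$ lie between $0$ and $Cg_k$. So \eqref{eq:formula} gives \eqref{eq:stepcurv}.

Finally, let $G$ be singular with $\dim G<k$. The tube $T_G$ meets $T_F$ only if $G\subset F$. In that case we use the notation of Lemma~\ref{lem:tubes}(iii). The vectors $y_G$ and $x'$ are projections of $y_F$, and $R_G^2=|x'|^2+2\varphi_F^2\rho(z_F)$. The point $\vartheta$ is parametrized by $(x'/|x'|,z_F)$. These formulas show that the new smooth structure on $T_F\cap T_G$ is again a product of the variables $(y_G,R_G)$ with a smooth structure in $\vartheta$. By Lemma~\ref{lem:tubes}(iii), the last term of \eqref{eq:difference} is $R_G^2$ times a tensor pulled back from $L_G$. It therefore changes only the link metric in \eqref{eq:product}. This proves $(*)$.
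\end{proof}

\subsection{Choice of the parameters}
It remains to arrange \eqref{eq:linkcond} at every stage.

\begin{lemma}\label{lem:defect}
Let $Z\subset M_k$ be closed in $P$. There are constants $C(F,Z)$, independent of the parameters, such that the following holds whenever $g_k$ has been constructed. At each $x\in Z$, either $\Rm_{g_k}\succeq\kappa$, or
\[
\Rm_{g_k}\succeq\kappa-C(F,Z)\,\eps_F
\]
for some singular face $F$ with $\dim F\geq k$ and $x\in T_F$.
\end{lemma}

\begin{proof}
If $x$ lies in no such tube, then $g_k=g_P$ near $x$. Otherwise, the faces in question are nested by Lemma~\ref{lem:tubes}(ii). Let $F$ be the smallest one. The later steps do not change the metric near $x$, so \eqref{eq:stepcurv} applies to $g_k$ at $x$.

The compact set $\partial F$ is covered by the open set $P\setminus Z$ and by the tubes of the proper faces of $F$ of dimension at least $k$. The point $x$ lies in none of these sets. Since $\varphi_F$ is small on $T_F$ only near $\partial F$, its value at $x$ has a positive lower bound that depends only on $F$, $Z$ and the fixed tubes.
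\end{proof}

For each singular face $G$, fix a cross-section $Z_G=\{y_G=y_0,\ R_G=R_0\}\subset T_G$ with $0<R_0<1$. It is a compact copy of $L_G$ in $M_{\dim G+1}$. Restricting \eqref{eq:conecurv} to $Z_G$ shows that $\Rm_{g_{\dim G+1}}\succeq\kappa-c$ along $Z_G$ implies $\Rm_h\succeq1-c$ for the link metric of $G$. Moreover, a singular face of larger dimension whose tube meets $Z_G$ contains $G$.

We now choose the parameters in order of \emph{increasing} dimension. Given $\eps_G$ for the finitely many proper faces $G$ of $F$, choose $\eps_F$ so small that
\begin{equation}\label{eq:choice}
C_F\eps_F\leq\frac\eps n,\qquad C(F,P)\,\eps_F\leq\eps,\qquad C(F,Z_G)\,\eps_F\leq\delta(n-\dim G-1,\eps_G)
\end{equation}
for all these $G$. Here $\eps$ is the constant of Theorem~\ref{thm:local}, and $C(F,P)$ refers to $k=0$. Any further positive upper bounds on the $\eps_F$ can be imposed at the same time.

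By Lemma~\ref{lem:defect} and decreasing induction on the dimension, \eqref{eq:linkcond} holds at every stage. We thus obtain a smooth orbifold metric $g=g_0$ on $M_0=P$. Lemma~\ref{lem:defect} with $Z=P$ gives Theorem~\ref{thm:local}(a), and (b) holds because $T_F\subset U$.

\subsection{Distances}
By \eqref{eq:lower} and \eqref{eq:choice}, we have $g\geq(1-\eps)g_P$ on $P\setminus S$. In the new smooth structure, $S$ is a locally finite union of suborbifolds of codimension at least two. Curves can therefore be perturbed to avoid $S$, and $d_g\geq(1-\eps)d$. Since $(P,d)$ is proper, $g$ is complete.

For the upper bound, take a sequence of parameter choices that satisfy \eqref{eq:choice}, with $\eps^i_F\to0$ for every $F$. Denote the resulting metrics and distances by $g^i$ and $d_i$. We claim that
\begin{equation}\label{eq:limsup}
\limsup_{i\to\infty}d_i(x_i,x')\leq d(x,x')\qquad\text{whenever }x_i\to x\text{ and }x'\text{ is regular.}
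\end{equation}
For each $F$, the sets $A_F$ shrink to $F$ as $i\to\infty$. So on each compact subset of $P\setminus S$ we eventually have $g^i=g_P$. This proves \eqref{eq:limsup} when $x$ is regular.

For $x$ in the interior of a singular face $F$, we use decreasing induction on $\dim F$. A fixed neighborhood of $x$ is eventually disjoint from $A_G$ for all singular $G\neq F$ with $\dim G\leq\dim F$. There $g^i$ is given by \eqref{eq:metric} for the face $F$. Along curves with constant $\bar y$, formula \eqref{eq:ybar} and the bound $|\nabla\rho|_\gamma^2\leq4\rho$ give $g^i\leq C\gamma$.

Fix a small $\sigma>0$. By Proposition~\ref{prop:cap}(d), we can join $x_i$ to a point $x_i''$ with $|z_F|=\sigma$ by such a curve, of length at most $C(\sigma+\eps_F^i)$. Any limit point $x''$ of the $x_i''$ satisfies $d(x,x'')\leq C\sigma$. It is regular or lies in the interior of a singular face of larger dimension. The induction hypothesis gives $\limsup d_i(x_i,x')\leq d(x,x')+C\sigma$. Letting $\sigma\to0$ proves \eqref{eq:limsup}.

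Regular points are dense, so the triangle inequality extends \eqref{eq:limsup} to two arbitrary convergent sequences. By compactness, $d_i\leq d+\eps$ on $Y\times Y$ for large $i$. This completes the proof of Theorem~\ref{thm:local}.\qed

\begin{rmk}\label{rmk:sharp}
One cannot take $\eps=0$ in Theorem~\ref{thm:local}(a). Let $P$ be the product of $\R$ with the surface of a cube, and let the width of $U$ tend to zero at infinity. Suppose that a complete Riemannian metric on the manifold $P$ has $\Ric\geq0$ and agrees with $g_P$ outside $U$. Since $P$ has two ends, the Cheeger--Gromoll theorem splits this metric as the product of $\R$ and a closed surface. The holonomy of a loop then tends to the identity as its length tends to zero. But outside $U$ there are arbitrarily short loops whose holonomy is a rotation by $\pi/2$.
\end{rmk}

\section{The exact curvature bound}\label{sec:exact}

For $\kappa\neq0$ the loss of $\eps$ is removed by scaling. For $\kappa=0$ we use the following consequence of Theorem~\ref{thm:BCR}, which is modeled on \cite{BCW}.

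\begin{lemma}\label{lem:flow}
Let $X_i$ be closed Riemannian $n$-orbifolds with $\Rm\succeq-c_i$, where $0\leq c_i\to c<\infty$. Suppose that their diameters are bounded above, their volumes are bounded below, and $X_i\to X$ in the Gromov--Hausdorff sense. Then a subsequence of their Ricci flows converges, for $t\in(0,t_0]$, to a flow $g(t)$ on an orbifold diffeomorphic to the $X_i$ in this subsequence. This flow satisfies $|\Rm|\leq K/t$ and $\Rm\succeq-Kc$, and it converges to $X$ as $t\searrow0$.
\end{lemma}

\begin{proof}
Multiply all the metrics by one large constant. By Bishop--Gromov comparison, the volume and segment hypotheses of Theorem~\ref{thm:BCR} hold with constants independent of this factor. The integral hypothesis holds once the factor is large.

The flows then satisfy $|\Rm|\leq K/t$ and $\ell\leq Kc_i$. The standard distance distortion estimates give $d_0-C\sqrt t\leq d_t\leq e^{Ct}d_0$. The compactness theorem for orbifold Ricci flows \cite[Proposition~5.5]{KL} yields a compact limit. The distance estimates identify its initial condition with $X$.
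\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\kappa=\pm1$, and let $g$ be given by Theorem~\ref{thm:local}. Then $(1-\kappa\eps)g$ has $\Rm\succeq\kappa$. By (c), these metrics converge to $P$ as $\eps\to0$ and $Y$ exhausts $P$. If $\kappa=0$ and $P$ is compact, apply Lemma~\ref{lem:flow} with $c=0$ to the metrics of Theorem~\ref{thm:local}.

It remains to treat $\kappa=0$ and noncompact $P$. Fix a regular point $x_0$ and $R\geq1$. Balls below are taken with respect to $d$. Let $g_i$ be given by Theorem~\ref{thm:local} with $\eps=i^{-2}$ and $Y=\overline B(x_0,3i)$, and with a fixed $U$ that avoids a neighborhood of $x_0$. We construct closed orbifolds $X_i$ with $\Rm\succeq-o(1)$ and bounded diameter, which contain open subsets $(1+o(1))$-bi-Lipschitz to $(B(x_0,R),g_i)$. Here $o(1)$ refers to $i\to\infty$, and constants may depend on $R$.

\emph{An almost convex function.} Put $b_i=i-d_{g_i}(\cdot,\partial B(x_0,i))$. By Hessian comparison, $\nabla^2b_i\geq-o(1)$ on bounded sets in the barrier sense. A subsequence converges locally uniformly to a $1$-Lipschitz function $b$, which is also the limit of $i-d(\cdot,\partial B(x_0,i))$. Since $P$ has nonnegative curvature, $b$ is convex. It equals $d(x_0,\cdot)$ along every ray from $x_0$. An unbounded sublevel set containing $x_0$ would contain such a ray, which is impossible. So $b>R+3$ outside some ball $B(x_0,D)$.

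We smooth $b_i$ on $B(x_0,3D)$ by Riemannian convolution \cite{GW}. This operation commutes with local isometries, so it is defined on orbifolds. Up to arbitrarily small errors, it preserves Lipschitz bounds, one-sided Hessian bounds, and one-sided bounds for the derivative along a given smooth vector field.

Choose a smooth convex nondecreasing function $\beta$ that vanishes on $(-\infty,R+1]$ and has $\beta(R+2)=1$. On $B(x_0,3D)\times\R$, with the metric $\bar g_i=g_i+ds^2$, put
\[
\Psi=\beta(b_i)+s^2,\qquad X_i=\{\Psi=1\}.
\]
For large $i$, the set $X_i$ is compact, lies in $B(x_0,D)\times[-1,1]$, and contains $B(x_0,R)\times\{1\}$ as an open subset. We have $\nabla^2\Psi\geq-o(1)$, and $|\nabla\Psi|\leq C$ where $|s|\leq2$.

\emph{Making $X_i$ convex.} Let $\phi$ be half the squared $\bar g_i$-distance from $(x_0,0)$. Near $X_i$ we have $|\nabla\phi|\leq C$ and $\nabla^2\phi\leq C$. Since $\Psi(x_0,0)=0$ and $\Psi$ is almost convex along minimizing geodesics, $\langle\nabla\phi,\nabla\Psi\rangle\geq\frac12$ almost everywhere near $X_i$. We smooth $\phi$ as above. It follows that $X_i$ is a smooth hypersurface. With respect to the outer normal $\nu$, it satisfies $\mathrm{II}\geq-o(1)$ and $\partial_\nu\phi\geq c>0$.

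In the metric $e^{2\eta_i\phi}\bar g_i$, the second fundamental form of $X_i$ is a positive multiple of $\mathrm{II}+\eta_i(\partial_\nu\phi)\bar g_i$. This is nonnegative if $\eta_i\searrow0$ slowly enough. The curvature tensor of this metric is
\[
e^{2\eta_i\phi}\Big(\Rm_{\bar g_i}-2\big(\eta_i\nabla^2\phi-\eta_i^2d\phi^2+\tfrac12\eta_i^2|d\phi|^2\bar g_i\big)\wedge\bar g_i\Big)\succeq-o(1).
\]
By the Gauss equation, the induced metric on $X_i$ also has $\Rm\succeq-o(1)$.

\emph{The diameter.} Let $(x,s)\in X_i$, and let $\sigma\colon[0,1]\to P$ be a minimizing $g_i$-geodesic from $x_0$ to $x$. The function $\psi=\beta(b_i\circ\sigma)$ satisfies $\psi(0)=0$, $\psi(1)\leq1$, $|\psi'|\leq C$ and $\psi''\geq-o(1)$. So it increases wherever $\psi\geq\frac12$, and hence $\psi\leq1$ throughout. The curves $(\sigma,\pm\sqrt{1-\psi})$ lie in $X_i$ and have bounded length. Thus every point of $X_i$ is at bounded distance from one of the two points $(x_0,\pm1)$, and a point with $s=0$ is at bounded distance from both. Such a point exists, because $b_i$ takes the value $R+2$. So $X_i$ is connected and has bounded diameter.

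The volumes of the $X_i$ are bounded below, since $g_i=g_P$ near $x_0$. By Lemma~\ref{lem:flow}, a subsequential limit of the $X_i$ is a limit of closed orbifolds with $\Rm\succeq0$. It contains a ball isometric to $B(x_0,R/3)$. Letting $R\to\infty$ and taking a diagonal sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
Clearly (i) implies (ii). If (ii) holds, all links are homeomorphic to spheres by \cite[Theorem~1.3 and Corollary~1.4]{Ka}, which gives (iii).

Assume (iii). We show by decreasing induction on $\dim F$ that all the groups $\Gamma$ in Section~\ref{sec:construction} are trivial. In codimension two the links are circles, so this is clear. At a later stage, $L_F=\Sph^m/\Gamma$ has no orbifold points by the induction hypothesis, so $\Gamma$ acts freely. Since $L_F$ is simply connected, $\Gamma$ is trivial. Hence all the orbifolds in the proof of Theorem~\ref{thm:main} are manifolds.
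\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
Apply Lemma~\ref{lem:flow} to the orbifolds of Theorem~\ref{thm:main}, which are homeomorphic to $P$. If $\kappa\geq0$, the bound $\Rm\succeq\kappa$ is preserved along their flows by Lemma~\ref{lem:b}, and it passes to the limit.
\end{proof}

\end{document}
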